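# The diffusive limit of the Boltzmann equation with large variations of concentration and temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the diffusive limit of the time-dependent Boltzmann equation on $\mathbb T^3$ when concentrations and temperature have variations of arbitrary size. The number of species and their masses are arbitrary. Convergence holds at rate $\varepsilon$ for as long as the limit is smooth, and uniformly in time when the limit relaxes to equilibrium. For Maxwell molecules we obtain the nonlinear Maxwell–Stefan equations. For one species we obtain the unsteady ghost-effect system.

## 1. Introduction

Consider $N\ge1$ species with masses $m_i>0$ on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, governed by
$$\mathcal TF:=\partial_tF+\varepsilon^{-1}v\cdot\nabla_xF=\varepsilon^{-2}Q(F,F).\tag{1}$$
Here $Q$ is the symmetric bilinear operator with
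$$Q_i(F,F)=\sum_j\int_{\mathbb R^3\times\mathbb S^2}B_{ij}\,\big(F_i(v')F_j(v_*')-F_i(v)F_j(v_*)\big)\,d\sigma\,dv_*,$$
$$v'=\frac{m_iv+m_jv_*+m_j|v-v_*|\sigma}{m_i+m_j},\qquad v_*'=\frac{m_iv+m_jv_*-m_i|v-v_*|\sigma}{m_i+m_j}.$$
We take $B_{ij}=|v-v_*|^\gamma b_{ij}(\cos\vartheta)$, where $\vartheta$ is the angle between $\sigma$ and $v-v_*$. We assume that $0\le\gamma\le1$ and that $b_{ij}=b_{ji}$ is bounded and positive almost everywhere. This includes hard spheres and the kernels of [4].

**Previous results.** The Maxwell–Stefan equations were derived formally from (1) in [7, 18]. To make this rigorous, Bondesan, Boudin, Briant and Grec [4] studied the linearization around Maxwellians with different velocities $\varepsilon u_i$. Bondesan and Briant [5] then constructed solutions within $O(\varepsilon)$ of such Maxwellians, and Briant and Grec [9] treated the Fick system similarly. In both works the concentrations are constant up to $O(\varepsilon)$, so their limits are constant. Other limits near a global Maxwellian appear in [14].

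With variations of order one, the formal limit of (1) contains thermal and concentration stresses that are absent from Navier–Stokes theory [20, 12, 22, 23, 2]. This is the *ghost-effect* system. It is locally well posed for $N=1$ [21]. Its best previous justifications are:

- Brull [10], for steady mixtures in one space dimension;
- Huang, Wang, Wang and Yang [17], for one species near a one-dimensional diffusion wave;
- Esposito, Guo, Marra and Wu [13], for the steady one-species problem in a three-dimensional bounded domain, with small temperature variation.

**What is new.** To my knowledge, Theorem 2 is the first justification of the time-dependent limit in more than one space dimension, even for one species. Corollary 3 is the first rigorous derivation of time-dependent Maxwell–Stefan diffusion from (1) with non-constant limiting concentrations. No smallness is required on finite time intervals, and a kinetic initial layer is allowed. We do not treat boundaries or acoustic waves of amplitude $\varepsilon$.

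**Method.** The obstacle, emphasized in [13], is a term of size $\varepsilon^{-1}$ in the energy estimate that acts on the fluid part of the remainder. We use the weight $\theta/M$ instead of $1/M$, where $M$ is the local Maxwellian and $\theta$ its temperature. The singular term then becomes exactly the convection of $M$ by the velocity of the remainder. We cancel it by letting the low frequencies of that velocity convect the reference Maxwellian. Dissipation controls the high frequencies.

We also use Caflisch's splitting of large velocities [11], the factorization idea of [15], and compensating functionals as in [19, 16]. Giving different weights to thermal and acoustic modes is familiar from Alazard's work on fluids [1].

## 2. Results

We view $F$ as a function of $(i,v)$ and write $\langle F\rangle=\sum_i\int F_i\,dv$. Let $1_i$ be the indicator of species $i$, let $m=\sum m_i1_i$, and let $E=m|v|^2/2$. The *moments* of $F$ are $\langle(1_i,mv,E)F\rangle$. With $\nu=(1+|v|)^\gamma$, define the spaces $L^2_\beta$ and $L^2_{\beta,\pm}$ by
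$$|F|_\beta^2=\langle F^2e^{\beta E}\rangle,\qquad |F|_{\beta,\pm}=|\nu^{\pm1/2}F|_\beta .$$
We omit $\beta$ when it is zero. The symmetric traceless part of a matrix $A$ is $A^\circ$. The positive constants $C,\kappa$ may change from line to line and do not depend on $\varepsilon$.

In this regime the leading pressure is constant, and we normalize it to $1$. For $c\in\Omega=(0,\infty)^N$ put
$$\theta=\frac1{\sum c_i},\qquad\rho=\sum m_ic_i,\qquad M_c(i,v)=c_i\Big(\frac{m_i}{2\pi\theta}\Big)^{3/2}e^{-E/\theta}.$$
Thus $c$ encodes both composition and temperature, and
$$\langle1_iM\rangle=c_i,\quad\langle1_iEM\rangle=\tfrac32c_i\theta,\quad\langle EM\rangle=\tfrac32,\quad\langle E^2M\rangle=\tfrac{15}4\theta.\tag{2}$$

Let $L=L_c=-2Q(M_c,\cdot)$. Its kernel is $M\operatorname{span}\{1_i,mv,E\}$. The projection onto the kernel that preserves moments is
$$P_cG=a\cdot\partial_cM+\theta^{-1}mv\cdot V\,M+p\,(E/\theta-\tfrac32)M,\tag{3}$$
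where $a_i=\langle1_iG\rangle$, $\rho V=\langle mvG\rangle$ and $p=\frac23\langle EG\rangle$. Write $P^\perp=1-P$, and let $L^{-1}$ be the inverse of $L$ on functions with zero moments.

By (2), $v\,\partial_{c_j}M$ has zero moments. There is therefore a unique vector $A_j(c)$, odd in $v$, with
$$LA_j=-v\,\partial_{c_j}M,\qquad\langle Ev\otimes A_j\rangle=0.$$
By isotropy, $\langle1_iv\otimes A_j\rangle=-D_{ij}(c)\,\mathrm{Id}$ for a matrix $D$. Given fields $c$ and $U$, define
$$F_1=\theta^{-1}mv\cdot U\,M+\sum_jA_j\cdot\nabla c_j,\qquad F_2^\perp=L^{-1}\big(Q(F_1,F_1)-P^\perp v\cdot\nabla F_1\big),$$
$$c_iu_i=\langle1_ivF_1\rangle=c_iU-\sum_jD_{ij}\nabla c_j,\qquad\rho u=\sum_im_ic_iu_i,\qquad\Sigma=\langle mv\otimes v\,F_2^\perp\rangle.$$
The limit system is
$$\boxed{\ \partial_tc+U\cdot\nabla c=\nabla\cdot(D(c)\nabla c),\qquad\partial_t(\rho u)+\nabla\cdot\Sigma+\nabla\Pi=0,\qquad\nabla\cdot U=0,\ }\tag{4}$$
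with $\int\Pi\,dx=0$. This is the ghost-effect system of the Hilbert expansion, written in terms of the energy flux $\langle EvF_1\rangle=\frac52U$.

We always have $LF_1=-v\cdot\nabla M$. For a solution of (4), the even function $F_2=F_2^\perp+\Pi(E/\theta-\frac32)M$ also satisfies
$$\partial_tM+v\cdot\nabla F_1-Q(F_1,F_1)+LF_2=0,\qquad P(\partial_tF_1+v\cdot\nabla F_2)=0.\tag{5}$$

Call a global smooth solution of (4) *relaxing* if $c$ stays in a compact subset of $\Omega$ and $(\nabla c,U)$ decays exponentially in every $H^s$. Write $\hat c$ for the spatial mean of $c$.

**Theorem 1.** *For all smooth data $c^{\rm in}:\mathbb T^3\to\Omega$ and $U^{\rm in}$ with $\nabla\cdot U^{\rm in}=0$, system (4) has a unique smooth solution on some interval $[0,T]$. The solution is global and relaxing if $\int\rho u\,dx=0$ initially and $\|c^{\rm in}-\hat c^{\rm in}\|_{H^5}+\|U^{\rm in}\|_{H^4}$ is below a threshold depending on $\hat c^{\rm in}$.*

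Below, bars denote quantities computed from a solution $(\bar c,U)$ of (4).

**Theorem 2.** *Let $(\bar c,U)$ be any smooth solution of (4) on $[0,T]$, $T<\infty$. Let $F^{\rm in}_\varepsilon=M_{\bar c(0)}+\varepsilon g_\varepsilon\ge0$, where, for some $\beta_0,K>0$,*
$$\|g_\varepsilon\|_{H^3_xL^2_{\beta_0}}\le K,\qquad\big\|\langle(1_i,mv,E)(g_\varepsilon-\bar F_1(0))\rangle\big\|_{L^2_x}\le K\varepsilon.\tag{6}$$
*Then there are $\beta,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, equation (1) has a unique solution $F_\varepsilon\in C([0,T];H^2_xL^2_\beta)\cap L^2(0,T;H^2_xL^2_{\beta,+})$ with this datum. It is nonnegative, and for $t\le T$,*
$$\|F_\varepsilon-M_{\bar c}\|_{L^2_xL^2_\beta}\le C\varepsilon,\qquad\|F_\varepsilon-M_{\bar c}\|_{L^\infty_xL^2_\beta}\le C\sqrt\varepsilon,\tag{7}$$
$$\|\varepsilon^{-1}F_\varepsilon^{\rm odd}-\bar F_1\|_{L^2_xL^2_\beta}\le C\big(\varepsilon+e^{-\kappa t/\varepsilon^2}\big),\tag{8}$$
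*where $F^{\rm odd}$ is the odd part in $v$.*

*If $(\bar c,U)$ is relaxing and the total momentum and energy are normalized by $\int\langle(mv,E)g_\varepsilon\rangle dx=0$, then $F_\varepsilon$ is global, and (7), (8) hold uniformly for $t\ge0$.*

By (8), the fluxes $\varepsilon^{-1}\int vF_{\varepsilon,i}\,dv$ converge to $\bar c_i\bar u_i$. Condition (6) holds for the non-equilibrium Maxwellians with densities $\bar c_i(0)$, velocities $\varepsilon\bar u_i(0)$ and temperature $\bar\theta(0)$.

**Corollary 3.** *Let $\gamma=0$ and $k_{ij}=\frac{m_im_j}{m_i+m_j}\int b_{ij}(1-\cos\vartheta)\,d\sigma$.*

*(a) The limiting densities and fluxes solve the Maxwell–Stefan equations*
$$\partial_tc_i+\nabla\cdot(c_iu_i)=0,\qquad-\nabla(\theta c_i)=\sum_jk_{ij}c_ic_j(u_i-u_j).$$

*(b) If $\theta$ is initially constant, it remains constant, and $\sum c_iu_i=U/\theta$ is divergence free.*

*(c) The equimolar closure $\sum c_iu_i=0$ is in general not propagated in time, even at constant temperature.*

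## 3. The collision operator

We use the following known facts [6, 3]. For a centered Maxwellian $M$ with a common temperature, write $L=\nu_M-K^++K^-$. Here $\nu_M\simeq\nu$, the operator $K^+=2Q^+(M,\cdot)$ is the gain part, and $K^\pm$ preserve positivity. On $L^2(M^{-1})$, the operators $K^\pm$ are compact, and $L$ is self-adjoint and nonnegative with the kernel stated above. In particular, $L$ has a spectral gap; see [8] for explicit bounds.

Set
$$\Phi=\Phi_c=(M_c/\theta)^{1/2},\quad\Gamma_c(f,g)=\Phi^{-1}Q(\Phi f,\Phi g),\quad\mathsf L_c=\Phi^{-1}L_c\Phi,\quad\mathsf P_c=\Phi^{-1}P_c\Phi.$$
Then $\mathsf P_c$ is an orthogonal projection in unweighted $L^2$.

**Lemma 4.** *The following hold uniformly on compact sets of the indicated parameters $(c,\beta)$, with $\beta>0$.*

*(a) $|Q(f,g)|_{\beta,-}\lesssim|f|_{\beta,+}|g|_\beta+|f|_\beta|g|_{\beta,+}$, separately for gain and loss. The same bound holds with $\beta=0$ for $\Gamma_c$ and its $c$-derivatives.*

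*(b) $\langle f\,\mathsf L_cf\rangle\ge\kappa|\mathsf P_c^\perp f|_+^2$.*

*(c) If $\beta\theta\le1$, then $K^\pm$ are bounded on $L^2_\beta$. For $\Lambda=R\,1_{|v|\le R}$ with $R$ large, $((L_c+\Lambda)h,h)_\beta\ge\kappa|h|_{\beta,+}^2$.*

*(d) If $\beta\theta<2$, then $|e^{-\tau L_c}P_c^\perp h|_\beta\le Ce^{-\kappa\tau}|h|_\beta$.*

*Proof.* (a) For $\Phi=\Phi_c$ or $\Phi=e^{-\beta E/2}$ we have $\Phi'\Phi'_*=\Phi\Phi_*$. Conjugation therefore just inserts a factor $\Phi_*$ in the collision integral. Cauchy–Schwarz and the pre-post collisional change of variables give
$$\int B\,\Phi_*|f'g_*'k|\le\Big(\int Bf^2g_*^2\Big)^{1/2}\Big(\int B\,\Phi_*^2k^2\Big)^{1/2}.$$
Now use $B\lesssim\nu+\nu_*$. The loss term is treated in the same way, and $c$-derivatives fall only on $\Phi_*$.

(b) For fixed $c$, combine the spectral gap with $\langle f\mathsf Lf\rangle\ge\kappa|f|_+^2-C|f|^2$. Uniformity follows because $\mathsf P_c$ and $\mathsf L_c=-2\Gamma_c(\theta\Phi,\cdot):L^2_+\to L^2_-$ are continuous in $c$.

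(c) Since $M_c\le Ce^{-\beta E}$, we have $|K^\pm h|\le CK_\beta^\pm|h|$, where $K_\beta^\pm$ belong to the Maxwellian $e^{-\beta E}$. These operators are compact on $L^2_\beta$. Thus, for any $\eta>0$ and large $R$,
$$|(K^\pm h,h)_\beta|\le\eta|h|_\beta^2+C_\eta|1_{|v|\le R}h|_\beta^2.$$
Uniformity in $\beta$ follows by rescaling $v$.

(d) First let $\beta\theta\le1$. Write $e^{-\tau L}h=h_1+h_2$, where
$$\partial_\tau h_1+(L+\Lambda)h_1=0,\qquad\partial_\tau h_2+Lh_2=\Lambda h_1,\qquad h_2(0)=0.$$
By (c), $h_1$ decays exponentially in $L^2_\beta$. Since $\Lambda$ has compact support, (b) shows that $P^\perp h_2$ decays exponentially in $L^2_{1/\theta}\subset L^2_\beta$. This proves the claim in this range.

For $1<\beta\theta<2$, use duality. The operator $e^{-\tau L}P^\perp$ is symmetric for the pairing $\langle fg/M\rangle$, under which $L^2_\beta$ is dual to $L^2_{2/\theta-\beta}$. ∎

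Call $G(c)$ a *coefficient* if, for each $\beta>0$, it is a smooth map from $\{c:\beta\theta(c)<2\}$ to $L^2_\beta$. This class contains $M_c$. It is stable under $\partial_c$, multiplication by polynomials, $Q$ and $P_c$.

It is also stable under $L_c^{-1}P_c^\perp$. Indeed, (d) bounds
$$(L_c+P_c)^{-1}=P_c+\int_0^\infty e^{-\tau L_c}P_c^\perp\,d\tau$$
on $L^2_\beta$. The map $c\mapsto L_c+P_c$ is smooth into $\mathcal B(L^2_\beta,L^2_{\beta'})$ for $\beta'<\beta$, so the resolvent identity gives smoothness of the inverse with an arbitrarily small loss in $\beta$.

Thus $F_1$ and $F_2$ are built from coefficients, and $D$ is smooth. For every coefficient $G$, the quotient $G(c')/\Phi_c$ is smooth with values in $L^2_+$ when $c'$ is near $c$.

## 4. The limit system

### Structure

Let $H_{ij}(c)=\delta_{ij}/c_i+\frac32\theta$, a positive definite matrix. Since $\partial_{c_i}\log M=\sum_kH_{ik}1_k-E$, the definition of $A_j$ gives
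$$(HD)_{ij}=\tfrac13\langle M^{-1}LA_i\cdot A_j\rangle.$$
Hence $HD$ is symmetric. It is positive definite because the $\partial_{c_j}M$ are linearly independent.

By isotropy,
$$\Sigma=\Big(-2\mu(c)\nabla U+\sum_j\alpha_j(c)\nabla^2c_j\Big)^\circ+\mathsf q_c(U,\nabla c),$$
where $\mathsf q_c$ is quadratic. With $\mathsf s=m(v\otimes v)^\circ$, the viscosity is $\mu=\frac1{10\theta}\langle\mathsf s:L^{-1}(\mathsf sM)\rangle>0$. Also $\rho u=\rho U-\sum_jd_j\nabla c_j$, where $d_j=\sum_im_iD_{ij}$.

The third-order terms in the momentum equation are gradients, since
$$\nabla\cdot(\alpha\nabla^2c_j)=\nabla(\alpha\Delta c_j)+\nabla^2c_j\nabla\alpha-\Delta c_j\nabla\alpha,$$
$$\partial_t(d\,\nabla c_j)=\nabla(d\,\partial_tc_j)+\partial_td\,\nabla c_j-\partial_tc_j\nabla d.$$
So (4) is equivalent to
$$\partial_tc-D(c)\Delta c=N_1,\qquad\rho\,\partial_tU-\mu\Delta U+\nabla\tilde\Pi=N_2,\qquad\nabla\cdot U=0.\tag{9}$$
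Here $N_1$ is quadratic in $(\nabla c,U)$. The term $N_2$ is a polynomial in $(\nabla c,U,\nabla^2c,\nabla U)$ without constant or linear terms. All coefficients are smooth in $c$.

### Proof of Theorem 1

Approximate the two equations in (9) by
$$\mathbb P_n(\mathsf A\,\partial_ty-\mathsf B\,\Delta y-\mathsf N)=0,\qquad y=\mathbb P_ny.$$
For $y=c-\hat c^{\rm in}$, take $(\mathsf A,\mathsf B,\mathsf N)=(H,HD,HN_1)$ and let $\mathbb P_n$ be Fourier truncation. For $y=U$, take $(\rho,\mu,N_2)$ and compose the truncation with the Leray projection. In both cases $\mathsf A$ and $\mathsf B$ are symmetric and positive definite.

For $s\ge4$ put
$$e_s=\|c-\hat c^{\rm in}\|_{H^{s+1}}+\|U\|_{H^s},\qquad e_s^+=\|\nabla c\|_{H^{s+1}}+\|\nabla U\|_{H^s}.$$
Constants below depend on $s$, a bound for $e_4$, and a compact set containing the range of $c$.

Suppose $z=\mathbb P_nz$ and $\mathbb P_n\mathsf Az=\mathbb P_n\varphi$. Differentiating, testing with derivatives of $z$ and using induction gives first $\|z\|_{H^2}\lesssim\|\varphi\|_{H^2}$, and then
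$$\|z\|_{H^k}\lesssim\|\varphi\|_{H^k}+\|\nabla c\|_{H^{k-1}}\|\varphi\|_{H^2}.\tag{10}$$
Moser's inequalities give $\|N_1\|_{H^s}+\|N_2\|_{H^{s-1}}\lesssim e_4e_s$. Consequently
$$\|\partial_t(c,U)\|_{H^2}\lesssim e_4,\qquad\|\partial_tc\|_{H^s}+\|\partial_tU\|_{H^{s-1}}\lesssim e_s^++e_4e_s.$$

Let $\tilde e_s^2\simeq e_s^2$ be the sum of the integrals $\int\mathsf A\,\partial^\alpha y\cdot\partial^\alpha y$, with $|\alpha|\le s+1$ for $c$ and $|\alpha|\le s$ for $U$. In its energy identity, the commutators and sources contribute at most $Ce_4e_s(e_s+e_s^+)$. Therefore
$$\frac d{dt}\tilde e_s^2+\kappa(e_s^+)^2\le Ce_4e_s^2.\tag{11}$$
The case $s=4$ gives a lifespan independent of $n$, on which all higher norms are bounded. Compactness yields a smooth solution. The same energy estimate for differences, in $H^1\times L^2$, gives uniqueness.

The quantities $\hat c$ and $\int\rho u\,dx$ are conserved. If the latter vanishes, then $|\int\rho U|\lesssim\|\nabla c\|_{L^2}$, so $e_s\lesssim e_s^+$ by Poincaré's inequality. For small $e_4(0)$, (11) gives global existence and exponential decay, first of $e_4$ and then of every $e_s$. ∎

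### Proof of Corollary 3

By Theorem 2, it suffices to prove the statements for solutions of (4).

(a) For $\gamma=0$, the weak form of $Q$ gives
$$\langle1_imv\,LG\rangle=\sum_jk_{ij}\big(c_j\langle1_ivG\rangle-c_i\langle1_jvG\rangle\big).$$
Apply this to $LF_1=-v\cdot\nabla M$.

(b) By this identity and self-adjointness, $L$ preserves $\mathcal M=M\operatorname{span}\{1_iv\}$. If $\sum\xi_j=0$, then $v\,(\xi\cdot\partial_cM)$ has components in $\mathcal M$, and hence so does $\sum\xi_jA_j$. On $\mathcal M$ we have $\langle EvG\rangle=\frac52\theta\langle vG\rangle$. It follows that $\sum_{i,j}D_{ij}\xi_j=0$.

Thus all columns of $D$ have the same sum $D_0(c)$. This sum is an eigenvalue of $D$, so it is positive. The total density $n=1/\theta$ solves $\partial_tn+U\cdot\nabla n=\nabla\cdot(D_0\nabla n)$, and $\sum c_iu_i=nU-D_0\nabla n$. Both claims follow.

(c) Take $N=2$ and $m_1=m_2=\theta=1$. Take constant kernels with $4\pi b_{12}=4\pi b_{22}=2$ and $4\pi b_{11}=2+\eta$, and let $U^{\rm in}=0$. Then $\rho u=U$, and $c_1u_1=-c_2u_2=-\nabla c_1$ at $t=0$.

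Put $\Sigma_i=\langle1_i(v\otimes v)^\circ F_2\rangle$. Since $F_1\in\mathcal M$, testing (5) with $1_i(v\otimes v)^\circ$ gives
$$2(\nabla(c_iu_i))^\circ=\sum_j4\pi b_{ij}\Big(-\tfrac34c_j\Sigma_i+\tfrac14c_i\Sigma_j+\tfrac12c_ic_j(u_i\otimes u_j)^\circ\Big).$$
Solving these two equations at $t=0$ yields
$$\Sigma=\frac{\eta\,(3\nabla c_1\otimes\nabla c_1-4c_1\nabla^2c_1)^\circ}{6+\eta c_1(c_1+2)}.$$
Hence $\partial_t\operatorname{curl}U|_{t=0}=-\frac76\eta\,\nabla\Delta c_1\times\nabla c_1+O(\eta^2)$. This is nonzero for $c_1=\frac12+\frac15(\cos2\pi x_1+\cos4\pi x_2)$ and small $\eta>0$. ∎

## 5. The modulated expansion

### Norms

Write $\partial_\varepsilon^\alpha=(\varepsilon\partial_x)^\alpha$. For a Hilbert-valued function $y$ on $\mathbb T^3$ put
$$\|y\|^2=\sum_{|\alpha|\le2}\|\partial_\varepsilon^\alpha y\|_{L^2}^2,\qquad[y]=\|y\|_{L^\infty}+\varepsilon^{1/2}\|\nabla^2y\|_{L^2}.$$
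Subscripts $\beta,\pm$ specify the velocity norm. The Sobolev and Agmon inequalities give $[y]\lesssim\|y\|_{H^2}$ and
$$[y]\lesssim\|y\|_{L^2}+\varepsilon^{-1/2}\big(\|\nabla y\|_{L^2}+\varepsilon\|\nabla^2y\|_{L^2}\big)\lesssim\varepsilon^{-3/2}\|y\|.\tag{12}$$
Leibniz's rule and $\|\nabla y\|_{L^4}^2\lesssim\|y\|_{L^\infty}\|\nabla^2y\|_{L^2}$ then give
$$\|yz\|\lesssim[y]\,\|z\|,\qquad[yz]\lesssim[y][z].\tag{13}$$
The same proof applies to each product in Lemma 4(a), with the bracket on either factor.

### The ansatz

Fix a solution $(\bar c,U)$ of (4) and put $\delta(t)=\|(\nabla\bar c,U)\|_{H^{20}}$. Apply (10), with the Leray projection, to (9) and its time derivative. It shows that $\nabla\bar c$, $\partial_t\bar c$, $U$, $\bar\Pi$ and their first time derivatives are $O(\delta)$ in $C^6_x$.

We seek a solution of (1) in the form
$$F=M_c+\varepsilon\,(G+\ell+\Phi_cf+h),\qquad c=\bar c+w,\qquad G=F_1+\varepsilon\bar F_2.\tag{14}$$
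From now on, $M,F_1,L,\Phi,\Gamma,\mathsf L,\mathsf P$ are computed from $(c,U)$.

Let $J$ be the projection onto Fourier modes $|k|\le1/\varepsilon$. The field $c$ solves
$$\partial_tc+(U+JV)\cdot\nabla c=\nabla\cdot(D(c)\nabla c),\qquad V=\rho^{-1}\langle mv\,\Phi f\rangle.\tag{15}$$

The initial layer is $\ell=\exp(-tL_{\bar c(0)}/\varepsilon^2)\ell^{\rm in}$, where $\ell^{\rm in}$ has zero moments.

The residual of $M+\varepsilon G$ in (1) is $\mathcal R_0+\varepsilon\mathcal R_1$, where
$$\mathcal R_0=\partial_tM+v\cdot\nabla F_1-Q(F_1,F_1)+L\bar F_2,$$
$$\mathcal R_1=\partial_tF_1+v\cdot\nabla\bar F_2+\varepsilon\partial_t\bar F_2-Q(2F_1+\varepsilon\bar F_2,\bar F_2).$$
Taking moments and using (15), we find
$$P\mathcal R_0=-JV\cdot\nabla M.\tag{16}$$

Let $\chi=1_{|v|\le\varepsilon^{-1/4}}$ and $\omega=(\varepsilon\partial_t+v\cdot\nabla)\log\Phi$. The function $\omega$ is a cubic polynomial in $v$. Substitution shows that (14) solves (1) if
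$$\mathcal Tf+\varepsilon^{-2}\mathsf Lf=\varepsilon^{-1}S+\varepsilon^{-2}\Lambda h/\Phi,\tag{17}$$
$$S=-\chi\omega f+\Gamma(2G/\Phi+f,f)-(\mathcal R_0+\varepsilon\mathcal R_1)/\Phi,$$
and
$$\begin{aligned}\mathcal Th+\varepsilon^{-2}(L+\Lambda)h={}&\varepsilon^{-1}Q(2G+2\Phi f+\ell+h,\ \ell+h)-\varepsilon^{-1}(1-\chi)\omega\Phi f\\&-\varepsilon^{-1}v\cdot\nabla\ell-\varepsilon^{-2}(L_c-L_{\bar c(0)})\ell.\end{aligned}\tag{18}$$

Put $X=\|f\|+\|w\|+\|\nabla^2w\|$.

**Proposition 5.** *Suppose $T\le\varepsilon^{-1/4}$, and $\bar c$ takes values in a compact set $\mathcal K\subset\Omega$ on which $3\beta\theta\le1$. Suppose also that*
$$\sup_{[0,T]}\delta+\int_0^T\delta\,dt+\|\ell^{\rm in}\|_{H^3_xL^2_{3\beta}}+\varepsilon^{-1}\|h^{\rm in}\|_\beta\le K.$$
*For $\varepsilon\le\varepsilon_0$, the system (15), (17), (18) with data $(w,f,h)=(0,0,h^{\rm in})$ has a solution on $[0,T]$ with $X+\|h\|_\beta\le C\varepsilon$. The constants $\varepsilon_0,C$ depend only on $\mathcal K,K,\beta$ and the collision model.*

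## 6. Proof of Proposition 5

We prove a priori estimates under the assumption
$$X+\|h\|_\beta\le\varepsilon^{3/4},\tag{19}$$
and construct the solution in Step 7. Define the dissipation terms
$$Y_1^2=\varepsilon^{-2}\sum_{|\alpha|\le2}\|\mathsf P^\perp\partial_\varepsilon^\alpha f\|^2_{L^2_xL^2_+},\qquad Y_2^2=\sum_{|\alpha|\le1}\|\nabla\partial_\varepsilon^\alpha f\|_{L^2_xL^2_+}^2,$$
$$Y_3=\|\nabla^3w\|,\qquad Y=Y_1+Y_2+Y_3,\qquad W=\|\nabla^2w\|.$$
Errors will be measured by
$$\lambda=\delta+\varepsilon^{1/4},\qquad Z=\lambda X+\varepsilon^{1/4}Y+\varepsilon\delta+\varepsilon^{-1}\|h\|_\beta,$$
$$\mathcal N=Z(X+Y+Z)+\varepsilon^{-2}\|h\|_\beta X.$$
From (12) and (19),
$$\begin{gathered}[w]\lesssim X,\qquad[\nabla c]+[\varepsilon\nabla^2c]\lesssim\lambda,\qquad[\varepsilon f]+[\varepsilon h]_\beta\lesssim\varepsilon^{1/4},\\\|f\|_+\lesssim X+\varepsilon Y,\qquad X\big([f]_++[\nabla^2c]\big)\lesssim Z.\end{gathered}\tag{20}$$
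In particular, for a smooth, possibly operator-valued, function $\phi$ and $|\alpha|\le2$,
$$\|\partial_\varepsilon^\alpha(\phi(c)y)-\phi(c)\partial_\varepsilon^\alpha y\|_{L^2}\lesssim\varepsilon\lambda\|y\|.\tag{21}$$
The definition of $J$ gives
$$\|JV\|\lesssim X,\qquad\|\nabla JV\|+\varepsilon^{-1}\|V-JV\|_{L^2}\lesssim\|\nabla V\|_{L^2}\lesssim Y_2+\lambda X.\tag{22}$$

### Step 1. The modulation

By (9) and (15), $\partial_tw-D(\bar c)\Delta w=q$, where
$$q=(D(c)-D(\bar c))\Delta c+N_1-\bar N_1-JV\cdot\nabla c.$$
Estimates (13), (20) and (22) give $\|q\|\lesssim\lambda X$ and $\|\nabla q\|\lesssim Y_2+Z$. Hence
$$\|\partial_tw\|\lesssim W+\lambda X\lesssim X,\qquad\|\nabla\partial_tw\|\lesssim Y+Z,\qquad[\varepsilon\partial_tc]\lesssim\lambda.\tag{23}$$

For $k=0,1,2$ set
$$\mathcal W_k=\sum_{|\alpha|\le2}\int H(\bar c)\,\partial_\varepsilon^\alpha\nabla^kw\cdot\partial_\varepsilon^\alpha\nabla^kw\,dx.$$
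In its energy identity, positivity of $HD$ gives the dissipation $\kappa\|\nabla^{k+1}w\|^2$. Derivatives of the coefficients contribute at most $C\delta X(X+Y)$. Integrating by parts once when $k\ge1$, the source contributes at most $C\|q\|X$ for $k\le1$, and at most $C\|\nabla q\|(Y_3+\delta X)$ for $k=2$. Therefore
$$(\mathcal W_0+\mathcal W_1)'+\kappa W^2\le C\mathcal N,\qquad\mathcal W_2'+\kappa Y_3^2\le CY_2^2+C\mathcal N.\tag{24}$$

### Step 2. Size of the source

We claim that
$$\|S\|_-\lesssim W+Z.\tag{25}$$

The coefficients of $\omega$ have bracket norm $O(\lambda)$. Splitting each $\partial_\varepsilon^\alpha f$ with $\mathsf P$ gives
$$\|\chi\omega f\|\lesssim\lambda\,(X+\varepsilon^{-3/4}\varepsilon Y_1)\lesssim Z.$$
Since $[G/\Phi]_+\lesssim\lambda$, Lemma 4(a) and (20) give
$$\|\Gamma(2G/\Phi+f,f)\|_-\lesssim\lambda\|f\|_++[f]_+\|f\|\lesssim Z.$$

Apart from $L\bar F_2$, the residual $\mathcal R_0$ is a sum of coefficients multiplied by $\partial_tc$, $\nabla^2c$, $\nabla U$, or quadratic expressions in $(\nabla c,U)$. By (5), it vanishes when $c=\bar c$. Subtracting that identity gives
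$$\|\mathcal R_0/\Phi\|\lesssim\|\partial_tw\|+W+\lambda X.$$
Directly from its definition, $\|\mathcal R_1/\Phi\|\lesssim\|\nabla\partial_tw\|+\lambda X+\delta$. With (23), this proves (25).

By (21), the function $g=\partial_\varepsilon^\alpha f$, $|\alpha|\le2$, therefore satisfies
$$\mathcal Tg+\varepsilon^{-2}\mathsf Lg=\varepsilon^{-1}S_\alpha+\varepsilon^{-2}\partial_\varepsilon^\alpha(\Lambda h/\Phi),\qquad\|S_\alpha\|_{L^2_xL^2_-}\lesssim W+Z.\tag{26}$$

### Step 3. The cancellation

Let $(\cdot,\cdot)$ be the unweighted scalar product in $(x,i,v)$. The key estimate is
$$\varepsilon^{-1}|(S,\mathsf Pf)|\lesssim WY_2+\mathcal N.\tag{27}$$

By (3), $\mathsf Pf=\Phi(\psi+mv\cdot V)$, with $\psi(t,x,\cdot)\in\operatorname{span}\{1_i,E\}$. Parity and isotropy give
$$\begin{aligned}\big\langle(v\cdot\nabla\log\Phi)(\mathsf Pf)^2\big\rangle&=\big\langle\psi\,(mv\cdot V)\,v\cdot\nabla(M/\theta)\big\rangle\\&=\tfrac23\big\langle\psi E\,V\cdot\nabla(M/\theta)\big\rangle=\langle\psi\,V\cdot\nabla M\rangle.\end{aligned}\tag{28}$$
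The last equality follows from (2). For $\psi=1_i$, both sides equal $V\cdot\nabla c_i$. For $\psi=E$, both vanish. This is where the factor $\theta$ in $\Phi$ is needed.

Combining (16), (28) and (22), we obtain
$$\begin{aligned}\big|\big((v\cdot\nabla\log\Phi)\mathsf Pf+\mathcal R_0/\Phi,\ \mathsf Pf\big)\big|&=\Big|\int\langle\psi\,(V-JV)\cdot\nabla M\rangle\,dx\Big|\\&\lesssim\varepsilon\lambda X(Y_2+\lambda X)\lesssim\varepsilon\mathcal N.\end{aligned}$$

The $\Gamma$ term in $S$ is orthogonal to $\mathsf Pf$. The remaining parts of $(\chi\omega f,\mathsf Pf)$ satisfy
$$|(\chi\omega\mathsf P^\perp f,\mathsf Pf)|\lesssim\varepsilon\lambda XY_1,\qquad|((1-\chi)\omega\mathsf Pf,\mathsf Pf)|\lesssim\varepsilon\lambda X^2,$$
$$|((\varepsilon\partial_t\log\Phi)\mathsf Pf,\mathsf Pf)|\lesssim\varepsilon\big(\delta X^2+\|\partial_tw\|\,[f]\,X\big)\lesssim\varepsilon XZ.$$
Here we used the Gaussian decay of $\mathsf Pf$, together with (20) and (23).

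It remains to treat $\mathcal R_1$. Put $z=\rho u-\bar\rho\bar u$. By (5) and parity,
$$(\mathcal R_1/\Phi,\mathsf Pf)=\int V\cdot\partial_tz\,dx+O(\varepsilon\delta X).$$
From $\rho u=\rho U-\sum d_j(c)\nabla c_j$ we get the pointwise bound
$$\Big|\partial_tz+\nabla\sum_jd_j(c)\partial_tw_j\Big|\lesssim\lambda\big(|w|+|\nabla w|+|\partial_tw|\big).$$
Integration by parts gives
$$\Big|\int V\cdot\partial_tz\,dx\Big|\lesssim\|\nabla V\|_{L^2}\|\partial_tw\|+\lambda X^2\lesssim WY_2+\mathcal N.$$
This proves (27).

Now pair (26) with $g$. For $\alpha\ne0$, use $\|g\|_{L^2_xL^2_+}\le\varepsilon Y_2$. For $\alpha=0$, use (25) against $\mathsf P^\perp f$ and (27) against $\mathsf Pf$. With Lemma 4(b), this yields
$$\frac d{dt}\|f\|^2+\kappa Y_1^2\le CW(Y_1+Y_2)+C\mathcal N.\tag{29}$$

### Step 4. Dissipation of the fluid part

Let $g=\partial_\varepsilon^\alpha f$ with $|\alpha|\le1$, and put $e=Y_1+W+Z$. By (26) and (20),
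$$\|\varepsilon\mathcal Tg\|_{L^2_xL^2_-}+\|\nabla\mathsf P^\perp g\|_{L^2_xL^2_+}\lesssim e.$$
In this step, $(a,V,p)$ denote the coordinates (3) of $P(\Phi g)$. Define also
$$\tau=\langle m(v\otimes v)^\circ\Phi g\rangle,\qquad j_k=\langle v\,(\partial_{c_k}\log M)\,\Phi g\rangle.$$
These depend only on $\mathsf P^\perp g$, so $\|\nabla(\tau,j)\|_{L^2}\lesssim e$.

Take the corresponding moments of the equation for $g$. When $\nabla$ or $\varepsilon\partial_t$ falls on a function of $c$, the resulting term is $O(\lambda X)$ in $L^2$. Thus, up to errors $O(e)$ in $L^2_x$,
$$\varepsilon\partial_ta+c\,\nabla\cdot V=0,\qquad\varepsilon\partial_tp+\tfrac53\nabla\cdot V=0,\qquad\varepsilon\partial_t(\rho V)+\nabla p=0,$$
$$\varepsilon\partial_t\tau+2(\nabla V)^\circ=0,\qquad\varepsilon\partial_tj_k+\sum_lC_{kl}\nabla a_l+C_k\nabla p=0.$$
The $C_k$ are bounded, and $C_{kl}=\frac13\langle|v|^2\partial_{c_k}M\,\partial_{c_l}M/M\rangle$ is uniformly positive definite.

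Let $r=\|\nabla(a,V,p)\|_{L^2}$. Use $\int2(\nabla V)^\circ:\nabla V\ge\|\nabla V\|_{L^2}^2$ and integrate by parts. This gives
$$\frac d{dt}\,\varepsilon\!\int\tau:\nabla V+\|\nabla V\|_{L^2}^2\le Ce(r+e),$$
$$\frac d{dt}\,\varepsilon\!\int\rho V\cdot\nabla p+\|\nabla p\|_{L^2}^2\le C\|\nabla V\|_{L^2}^2+Ce(r+e),$$
$$\frac d{dt}\,\varepsilon\!\int\sum_kj_k\cdot\nabla a_k+\kappa\|\nabla a\|_{L^2}^2\le C\|\nabla p\|_{L^2}^2+Ce(r+e).$$
Add these inequalities with successively smaller weights, and sum over $|\alpha|\le1$. Since $\|\nabla g\|_{L^2_xL^2_+}\lesssim r+e$, we obtain a functional $I$ with
$$|I|\le C\|f\|^2,\qquad I'+Y_2^2\le C(Y_1^2+W^2)+C\mathcal N.\tag{30}$$

### Step 5. The initial layer and the large velocities

First,
$$\|\ell(t)\|_{H^3_xL^2_{2\beta}}\le Ce^{-\kappa t/\varepsilon^2}.\tag{31}$$
Indeed, each $\partial_x^\alpha\ell$ has zero moments and solves the layer equation with a source made of lower derivatives of $\ell$. Apply Lemma 4(d) and Duhamel's formula inductively, decreasing the exponent slightly from $3\beta$ at each step.

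We now bound the right side of (18) in $\|\cdot\|_{\beta,-}$.

- The collision terms containing $h$ are $O(\varepsilon^{-7/4}\|h\|_{\beta,+})$, by Lemma 4(a) and (20).
- The other terms containing $\ell$ are $O(\varepsilon^{-1}e^{-\kappa t/\varepsilon^2})$. This follows from (31) and the bound $[c(t)-\bar c(0)]\lesssim t/\varepsilon$ given by (23).
- The term containing $1-\chi$ is $O(\varepsilon^n)$ for every $n$, because $\Phi e^{\beta E/2}\lesssim e^{-\beta E/2}$.

Lemma 4(c) and (21) therefore give
$$\frac d{dt}\|h\|_\beta^2+\kappa\varepsilon^{-2}\|h\|_{\beta,+}^2\le C\big(e^{-\kappa t/\varepsilon^2}+\varepsilon^6\big).$$
Consequently
$$\|h(t)\|_\beta\le C\big(\varepsilon e^{-\kappa t/\varepsilon^2}+\varepsilon^4\big).\tag{32}$$

### Step 6. Closing the estimate

Set
$$\mathcal E=\|f\|^2+\kappa_1I+\kappa_2\mathcal W_2+K_1(\mathcal W_0+\mathcal W_1).$$
Choose $\kappa_1$ small, then $\kappa_2\ll\kappa_1$, and then $K_1$ large. Then $\mathcal E\simeq X^2$, and (24), (29), (30) give $\mathcal E'+\kappa Y^2\le C\mathcal N$.

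For any $\eta>0$, Young's inequality gives
$$\mathcal N\le(\eta+C\varepsilon^{1/4})Y^2+C_\eta\Big(\lambda X^2+\varepsilon^2\delta+\varepsilon^{-2}\|h\|_\beta\big(X+\|h\|_\beta\big)\Big).$$
Taking $\eta$ and $\varepsilon$ small and using (32), we obtain
$$\mathcal E'+\kappa Y^2\le C\big(\delta+\varepsilon^{1/4}+\varepsilon^{-2}e^{-\kappa t/\varepsilon^2}\big)(\mathcal E+\varepsilon^2).\tag{33}$$
The first bracket has bounded integral on $[0,T]$. Since $\mathcal E(0)=0$, Gronwall's lemma gives $X+\|h\|_\beta\le C\varepsilon$. For small $\varepsilon$ this strictly improves (19).

### Step 7. Existence

Fix $\varepsilon$ small and let $y=(w,f,h)$. Define spaces $\mathbb V\subset\mathbb H$ by the norms
$$\|y\|_{\mathbb H}=X+\|h\|_\beta,\qquad\|y\|_{\mathbb V}=\|y\|_{\mathbb H}+\|\nabla^3w\|+\varepsilon^{-1}\big(\|f\|_++\|h\|_{\beta,+}\big).$$
Keep on the left of the system the linear operators
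$$\partial_t-D(\bar c)\Delta,\qquad\mathcal T+\varepsilon^{-2}\mathsf L_{\bar c},\qquad\mathcal T+\varepsilon^{-2}(L_{\bar c}+\Lambda).$$
With the symmetrizer $H(\bar c)$ for the first, they satisfy Gårding inequalities on $\mathbb V$ whose leading constants do not depend on $\varepsilon$.

Truncations in Fourier modes and in $|v|$ commute with $\mathcal T$. They give solutions of the linear problem in $C_t\mathbb H\cap L^2_t\mathbb V$ for sources in $L^2_t\mathbb V'$, and they justify the energy identities above. On sufficiently short intervals, the solution operator is bounded independently of $\varepsilon$.

Eliminate $\partial_tw$ using its equation, and call the remaining right side $\mathcal F(t,y)$. On the ball (19),
$$\|\mathcal F(y)-\mathcal F(\tilde y)\|_{\mathbb V'}\le C\varepsilon^{1/4}\|y-\tilde y\|_{\mathbb V}+C_\varepsilon\big(1+\|y\|_{\mathbb V}+\|\tilde y\|_{\mathbb V}\big)\|y-\tilde y\|_{\mathbb H}.$$
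To see this, note that the $\mathbb V$-norm is needed only for $(D(c)-D(\bar c))\Delta w$, for the collision terms (including $\mathsf L_c-\mathsf L_{\bar c}$ and $L_c-L_{\bar c}$), and for $\nabla^3w$ in $\mathcal R_1$. In each term, only one factor needs this norm. Its coefficient, measured in $\mathbb V'$, is $O(\varepsilon^{1/4})$ by Lemma 4(a) and (20). All other terms are Lipschitz from $\mathbb H$ to $\mathbb V'$, since $H^2$ is an algebra, $J$ is smoothing and $\chi$ has compact support.

The contraction principle now applies in a small ball around the free linear solution, on an interval so short that this solution has small $L^2_t\mathbb V$-norm. It gives a local solution from any datum in the interior of (19).

Steps 5 and 6 bound this solution in $L^\infty_t\mathbb H\cap L^2_t\mathbb V$. Hence $\mathcal F\in L^2_t\mathbb V'$, and the solution has a limit in $\mathbb H$ at any finite endpoint. It therefore continues to time $T$. ∎

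## 7. Proof of Theorem 2

**Finite time.** Let $\mathcal K$ be a compact neighborhood of the range of $\bar c$. Choose $\beta$ with $3\beta\le\beta_0$ and $3\beta\theta\le1$ on $\mathcal K$. Set
$$\ell^{\rm in}=P^\perp_{\bar c(0)}\big(g_\varepsilon-\bar F_1(0)\big),\qquad h^{\rm in}=P_{\bar c(0)}\big(g_\varepsilon-\bar F_1(0)\big)-\varepsilon\bar F_2(0).$$
Since $\|y\|\lesssim\|y\|_{L^2}+\varepsilon^2\|y\|_{H^2}$, condition (6) gives $\|h^{\rm in}\|_\beta\le C\varepsilon$. Proposition 5 applies, and (14) solves (1) with the required datum.

We have $[w]\lesssim\varepsilon$ and $\varepsilon[\Phi f+h]_\beta\lesssim\sqrt\varepsilon$. Together with Proposition 5 and (31), this gives (7). Since $M_c$ and $\bar F_2$ are even in $v$,
$$\varepsilon^{-1}F^{\rm odd}-\bar F_1=(F_1-\bar F_1)+(\ell+\Phi f+h)^{\rm odd},$$
which gives (8).

**Positivity.** Write $F=M_c+F^\flat$, so that $\|F^\flat\|_{L^\infty_xL^2_\beta}\lesssim\sqrt\varepsilon$. The collision frequency of $F$ is then at least $\kappa\nu$. For $F_-=\max(-F,0)$ we have
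$$-Q^+(F,F)\le2Q^+(M_c+|F^\flat|,F_-).$$
Test (1) with $-F_-e^{\beta E}$. Lemma 4(a), (c) and Young's inequality give
$$\frac d{dt}\|F_-\|^2_{L^2_xL^2_\beta}\le C_\varepsilon\big(1+\|F^\flat\|^2_{L^\infty_xL^2_{\beta,+}}\big)\|F_-\|^2_{L^2_xL^2_\beta}.$$
The coefficient is integrable in time, so $F_-=0$.

**Uniqueness.** If $F+z$ is another solution in the stated class, then
$$\mathcal Tz+\varepsilon^{-2}L_cz=\varepsilon^{-2}Q(2F^\flat+z,z).$$
The same estimate, with $2F^\flat+z$ in place of $F^\flat$, gives $z=0$ as long as $\|z\|_{L^\infty_xL^2_\beta}$ is small. By continuity, $z=0$ throughout.

**Infinite time.** Suppose $(\bar c,U)$ is relaxing. Proposition 5 applies up to $t_1=\varepsilon^{-1/4}$ with uniform constants. We show that $F(t_1)$ is within $O(\varepsilon^2)$ of its global equilibrium, and then restart.

Let $c_\infty$ be the constant limit of $\bar c$. Test (15) with $H(c_\infty)(c-\hat c)$. When $c$ is uniformly close to $c_\infty$, the Sobolev inequality gives
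$$\frac d{dt}\int H(c_\infty)(c-\hat c)\cdot(c-\hat c)\,dx+\kappa\|\nabla c\|_{L^2}^2\le C\|U+JV\|_{L^3}\|\nabla c\|_{L^2}^2.$$
By Bernstein's inequality, $\|JV\|_{L^3}\lesssim\varepsilon^{-1/2}X\lesssim\sqrt\varepsilon$. Hence, after a time independent of $\varepsilon$, the inequality applies and its right side is absorbed. Thus $\|(c-\hat c)(t_1)\|_{L^2}\le Ce^{-\kappa t_1}$.

Since $\nabla^2c$ is bounded in $L^2$, it follows that $\|(c-\hat c)(t_1)\|\lesssim\varepsilon^2$. Also $\|G(t_1)\|_\beta\lesssim\delta(t_1)+X\lesssim\varepsilon$. With $c_i^*=\int\langle1_iF\rangle dx$, formula (14) now gives
$$\|F(t_1)-M_{c^*}\|_\beta\le C\varepsilon^2,\qquad|c^*-c_\infty|\le C\varepsilon.$$
By the normalization and the conservation laws, $F$ and $M_{c^*}$ have the same total moments.

Restart the construction at $t_1$, with the constant solution $(c^*,0)$ of (4), with $\ell=0$, and with $h^{\rm in}=\varepsilon^{-1}(F(t_1)-M_{c^*})$. Now $\delta=0$, and (15) gives $c\equiv c^*$. Conservation implies $\int P(\Phi f+h)\,dx=0$. Poincaré's inequality and (32) then give $\mathcal E\lesssim Y^2+\varepsilon^2$. For small $\varepsilon$, (33) becomes
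$$\mathcal E'+\kappa\mathcal E\le C\varepsilon^2+C\varepsilon^{-2}e^{-\kappa(t-t_1)/\varepsilon^2}(\mathcal E+\varepsilon^2).$$

The restriction on $T$ was used only to integrate (33). So the solution is global, and $\|F(t)-M_{c^*}\|_\beta\le C\varepsilon^2$ for all $t\ge t_1$. On that interval, $\bar c-c^*$ and $\bar F_1$ are $O(\varepsilon)$. With (12), this proves (7) and (8) for all time. Positivity and uniqueness follow as before. ∎

## References

1. T. Alazard, *Low Mach number limit of the full Navier–Stokes equations*, Arch. Ration. Mech. Anal. 180 (2006).
2. C. Bardos, C. D. Levermore, S. Ukai, T. Yang, *Kinetic equations: fluid dynamical limits and viscous heating*, Bull. Inst. Math. Acad. Sin. 3 (2008).
3. N. Bernhoff, *Linearized Boltzmann collision operator: I. Polyatomic molecules modeled by a discrete internal energy variable and multicomponent mixtures*, arXiv:2201.01365.
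4. A. Bondesan, L. Boudin, M. Briant, B. Grec, *Stability of the spectral gap for the Boltzmann multi-species operator linearized around non-equilibrium Maxwell distributions*, arXiv preprint (2018).
5. A. Bondesan, M. Briant, *Stability of the Maxwell–Stefan system in the diffusion asymptotics of the Boltzmann multi-species equation*, arXiv:1910.08357.
6. L. Boudin, B. Grec, M. Pavić, F. Salvarani, *Diffusion asymptotics of a kinetic model for gaseous mixtures*, Kinet. Relat. Models 6 (2013).
7. L. Boudin, B. Grec, F. Salvarani, *The Maxwell–Stefan diffusion limit for a kinetic model of mixtures*, Acta Appl. Math. 136 (2015).
8. M. Briant, E. Daus, *The Boltzmann equation for a multi-species mixture close to global equilibrium*, Arch. Ration. Mech. Anal. 222 (2016).
9. M. Briant, B. Grec, *Rigorous derivation of the Fick cross-diffusion system from the multi-species Boltzmann equation in the diffusive scaling*, arXiv:2003.07891.
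10. S. Brull, *Problem of evaporation-condensation for a two component gas in the slab*, Kinet. Relat. Models 1 (2008).
11. R. Caflisch, *The fluid dynamic limit of the nonlinear Boltzmann equation*, Comm. Pure Appl. Math. 33 (1980).
12. A. De Masi, R. Esposito, J. Lebowitz, *Incompressible Navier–Stokes and Euler limits of the Boltzmann equation*, Comm. Pure Appl. Math. 42 (1989).
13. R. Esposito, Y. Guo, R. Marra, L. Wu, *Ghost effect from Boltzmann theory*, arXiv:2301.09427.
14. Z. Fang, K. Qi, *From the Boltzmann equation for gas mixture to the two-fluid incompressible hydrodynamic system*, arXiv:2408.03570.
15. M. Gualdani, S. Mischler, C. Mouhot, *Factorization of non-symmetric operators and exponential H-theorem*, Mém. Soc. Math. Fr. 153 (2017).
16. Y. Guo, *Boltzmann diffusive limit beyond the Navier–Stokes approximation*, Comm. Pure Appl. Math. 59 (2006).
17. F. Huang, Y. Wang, Y. Wang, T. Yang, *Justification of diffusion limit for the Boltzmann equation with a non-trivial profile*, arXiv:1505.02258.
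18. H. Hutridurga, F. Salvarani, *Maxwell–Stefan diffusion asymptotic for gas mixtures in non-isothermal setting*, arXiv:1712.06194.
19. S. Kawashima, *The Boltzmann equation and thirteen moments*, Japan J. Appl. Math. 7 (1990).
20. M. Kogan, V. Galkin, O. Fridlender, *Stresses produced in gases by temperature and concentration inhomogeneities*, Sov. Phys. Usp. 19 (1976).
21. C. D. Levermore, W. Sun, K. Trivisa, *Local well-posedness of a ghost effect system*, Indiana Univ. Math. J. 60 (2011).
22. Y. Sone, *Molecular Gas Dynamics*, Birkhäuser, 2007.
23. S. Takata, K. Aoki, *The ghost effect in the continuum limit for a vapor–gas mixture around condensed phases*, Transport Theory Statist. Phys. 30 (2001).
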